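\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\ten}{\otimes}
\newcommand{\cH}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\R}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\bN}{\mathbf N}
\newcommand{\bL}{\mathbf L}
\newcommand{\bK}{\mathbf K}
\newcommand{\bM}{\mathbf M}
\newcommand{\bS}{\mathbf S}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\ketbra}[1]{|#1\rangle\langle#1|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
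\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{exam}[lemma]{Example}
\allowdisplaybreaks

\begin{document}
\title[Families of subalgebras and quantum capacity]{Relative entropy for families of subalgebras and undecidability of the quantum capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The maximal relative entropy to one subalgebra is given by an index. We show that there is no computable analogue of this formula for the coherent information of a finite family of subalgebras. The completely bounded version of this quantity is additive but uncomputable, and it can increase when matrix algebras are replaced by finite von Neumann algebras as reference systems. As the main application we prove that, for every rational $r>0$, it is undecidable whether a finite dimensional memoryless channel has quantum capacity greater than $r$. It is also undecidable whether the capacity equals the coherent information, and no algorithm approximates the capacity assisted by symmetric side channels.
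\end{abstract}
\maketitle

\section{Introduction}

Pimsner and Popa \cite{PP} showed that the Jones index \cite{Jones} of an inclusion $\N\subset\M$ is closely tied to entropy. Gao, Junge and LaRacuente \cite{GJL} brought this connection into quantum information theory. They maximize the relative entropy $D(\rho||\N)$ from a state to the subalgebra and obtain the two quantities
\[D(\M||\N)=\sup_\rho D(\rho||\N),\qquad D_{cb}(\M||\N)=\sup_N D(M_N(\M)||M_N(\N)).\]
In finite dimensions both are logarithms of indices and have closed formulas. The first can be strictly superadditive under tensor products. The second is additive, and it does not change if $M_N$ is replaced by arbitrary finite von Neumann algebras \cite[Theorem 3.1, Proposition 3.4, Theorem 3.9]{GJL}. For later work on index and relative entropy see \cite{LW,Zhao,BGR}.

Superadditivity of an entropy difference is also the main obstacle in the theory of the quantum capacity. By the theorem of Lloyd, Shor and Devetak \cite{Lloyd,Shor,Devetak}, the best rate at which a channel $\Phi$ transmits qubits is
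\begin{equation}\label{LSD}
Q(\Phi)=\sup_m\frac1m I_c(\Phi^{\ten m}),\qquad I_c(\Phi)=\max_\rho\ H(\Phi(\rho))-H(\Phi^c(\rho)),
\end{equation}
where $H$ is the von Neumann entropy and $\Phi^c$ is the complementary channel. It is a long-standing problem to replace the supremum over $m$ by something effective. For a conditional expectation this can be done, and $Q$ is read off from the block structure of the subalgebra \cite{FW,TRO}.

In this paper we study the next case, that of a conditional expectation chosen at random. A \emph{weighted family} $\bN=(w_j,\N_j)_j$ consists of finitely many unital $*$-subalgebras $\N_j\subset B(\cH)$, with $\dim\cH<\infty$, and a probability vector $(w_j)$. It is \emph{rational} if the $w_j$ are rational and each $\N_j$ is given by a spanning set of rational matrices. Its channel is
\[\Phi_\bN(\rho)=\sum_j w_j\ketbra j\ten E_{\N_j}(\rho),\]
where $E_{\N}$ is the trace preserving conditional expectation. For a density $\rho$ on $\cH\ten F$, let $H_\N(\rho)$ be the entropy of its restriction to $\N\ten B(F)$, and put
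\[J(\bN,\rho)=\sum_jw_j\big(H_{\N_j}(\rho)-H_{\N_j'}(\rho)\big),\qquad I_{cb}(\bN)=\sup_{\dim F<\infty}\ \sup_\rho J(\bN,\rho).\]
Up to a term linear in $\rho$, each summand is the relative entropy to $\N_j\ten B(F)$ minus the relative entropy to $\N_j'\ten B(F)$, see \eqref{JD}. For $F=\C$ the maximum of $J$ is $I_c(\Phi_\bN)$. The number $I_{cb}(\bN)$ is the completely coherent information of $\Phi_\bN$ in the sense of Cross, Li and Smith \cite{CLS}. Like $D_{cb}$ it is additive, and so it is an upper bound for the capacity. Our first result shows that the other two properties of $D_{cb}$ are lost.

\begin{thmx}[cf. Theorem \ref{cb}]\label{A}\leavevmode
\begin{enumerate}
\item[i)] No algorithm computes $I_{cb}(\bN)$ within an additive error of $1$ for all rational weighted families $\bN$.
\item[ii)] There are a rational weighted family $\bN$, a finite von Neumann algebra $\R$ and a density $\rho\in B(\cH)\ten\R$ with $J(\bN,\rho)>I_{cb}(\bN)+1$.
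\end{enumerate}
\end{thmx}

The reference system in $I_{cb}$ is an external resource of unbounded size, and a sender who only has copies of $\Phi$ does not possess it. We show that it can be assembled from many uses of one fixed two-qubit channel. This leads to our main result.

\begin{thmx}[cf. Theorem \ref{main}]\label{B}
Fix a rational number $r>0$. There is an algorithm which assigns to each Turing machine $T$ a finite dimensional channel $\Phi_T$ with rational Choi matrix such that
\[Q(\Phi_T)>r\ \text{ if $T$ halts},\qquad Q(\Phi_T)=I_c(\Phi_T)=r\ \text{ if $T$ does not halt}.\]
Hence it is undecidable whether the quantum capacity of a channel exceeds $r$.
\end{thmx}

By \eqref{LSD} the inequality $Q(\Phi)>r$ can be confirmed by a finite search whenever it is true, so this problem is equivalent to the halting problem. We also show that no computable function bounds the number of channel uses needed in that search, and that the equality $Q(\Phi)=I_c(\Phi)$ is undecidable (Corollary \ref{uses}). For the capacity $Q_{ss}$ with symmetric side channels, introduced by Smith, Smolin and Winter \cite{SSW} as an additive upper bound for $Q$, even approximation is impossible.

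\begin{thmx}[cf. Theorem \ref{ss}]\label{Cc}
No algorithm computes $Q_{ss}(\Phi)$ within an additive error of $1$ for all channels with rational Choi matrix.
\end{thmx}

The decidability of capacity problems was raised by Wolf, Cubitt and P\'erez-Garc\'ia \cite{WCP}. Cubitt et al.\ \cite{CEM} proved that no fixed $m$ in \eqref{LSD} detects the capacity of all channels. Their result leaves room for a bound on $m$ that depends on the channel. Elkouss and P\'erez-Garc\'ia \cite{EP} proved uncomputability for channels with memory. Bhattacharyya, Mehta and Zhao \cite{BMZ} proved QMA-hardness for the quantum capacity, and uncomputability for an entanglement assisted one-shot zero-error capacity. To our knowledge, Theorem \ref{B} is the first undecidability result for the ordinary quantum capacity of a memoryless channel. It concerns exact comparison with a positive threshold. We do not determine whether $Q$ can be approximated, or whether $Q(\Phi)>0$ is decidable (see Remark \ref{limits}).

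The undecidability comes from the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji, Natarajan, Vidick, Wright and Yuen \cite{MIP}. We turn a nonlocal game into a family of subalgebras for which a nearly optimal reference system has to carry a nearly perfect strategy. The main point is that coherent inputs must not help, and this follows from data processing for the relative entropy to a subalgebra. Several ideas are borrowed. Games and contextuality were related to orthogonality graphs in \cite{CLMW,MR}, to entropy optimization with a quantum auxiliary system in \cite{BG}, and to multiple access channels in \cite{LALS}. The use of symmetric channels as helpers comes from \cite{SSW,SY}, and channels with a switch appear in \cite{CEM}. Our codes are a variant of quantum threshold secret sharing \cite{CGL}.

Section 2 collects the elementary properties of weighted families. Section 3 contains the construction from games and the proof of Theorem \ref{A}. Theorems \ref{B} and \ref{Cc} are proved in Section 4. The technical lemmas on strategies and codes are in the appendix.

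\section{Relative entropy and coherent information}

\subsection{Relative entropy to a subalgebra}
Hilbert spaces are finite dimensional, $\tr$ is the usual trace, and logarithms are to base $2$. We write $H(\al)=-\tr(\al\log\al)$ for every positive $\al$, normalized or not, and $D(\rho||\si)=\tr\rho(\log\rho-\log\si)$ for densities. We use three standard facts \cite{Watrous}: $D$ does not increase under channels, $\|\rho-\si\|_1^2\le2D(\rho||\si)$, and $|H(\rho_{AF})-H(\rho_F)|\le\log\dim A$. A map on $B(\cH)$ and its amplification to $B(\cH\ten F)$ are denoted by the same symbol.

For a unital $*$-subalgebra $\N\subset B(\cH)$ write
\[\cH=\oplus_i\,\C^{n_i}\ten\C^{l_i},\qquad \N=\oplus_i\,M_{n_i}\ten1,\qquad\N'=\oplus_i\,1\ten M_{l_i},\]
and let $p_i$ be the minimal central projections. Restriction of states to $\N$ is the channel $R_\N(\rho)=\oplus_i\tr_{\C^{l_i}}(p_i\rho p_i)$, whose output has dimension at most $\dim\cH$. For a density $\rho$ on $\cH\ten F$ we set
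\[H_\N(\rho)=H(R_\N(\rho)),\qquad J(\N,\rho)=H_\N(\rho)-H_{\N'}(\rho).\]
Thus $J(\N',\rho)=-J(\N,\rho)$, and $J$ vanishes for a maximal abelian subalgebra. Recall from \cite[Proposition 2.1]{GJL} that
\begin{equation}\label{DN}
D(\rho||\N\ten B(F)):=\inf_{\si\in\N\ten B(F)}D(\rho||\si)=D(\rho||E_\N(\rho))=H(E_\N(\rho))-H(\rho),
\end{equation}
the infimum being over densities. Since $H(E_\N(\rho))=H_\N(\rho)+\sum_i\tr(p_i\rho)\log l_i$, we get
\begin{equation}\label{JD}
J(\N,\rho)=D(\rho||\N\ten B(F))-D(\rho||\N'\ten B(F))+\sum_i\tr(p_i\rho)\log\frac{n_i}{l_i}.
\end{equation}

If $\R$ is a finite von Neumann algebra with a faithful normal tracial state $\tau$, we define $J(\N,\rho)$ for densities $\rho\in B(\cH)\ten\R$ in the same way, using $\tr\ten\tau$. This is consistent for $\R=B(F)$, because rescaling the trace shifts $H_\N$ and $H_{\N'}$ by the same constant.

\subsection{Weighted families}
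For $\bN=(w_j,\N_j)_j$ put $J(\bN,\rho)=\sum_jw_jJ(\N_j,\rho)$. Let $I_N(\bN)$ be the maximum of $J(\bN,\rho)$ over densities on $\cH\ten\C^N$, so that $I_N(\bN)$ increases to $I_{cb}(\bN)$. Given a second family $\bL=(u_i,\cL_i)_i$ we define
\[\bN\ten\bL=(w_ju_i,\ \N_j\ten\cL_i)_{j,i},\qquad\bN\oplus\bL=(w_ju_i,\ \N_j\oplus\cL_i)_{j,i}.\]

\begin{prop}\label{basic}
Let $\bN$ and $\bL$ act on spaces of dimensions $d_1$ and $d_2$.
\begin{enumerate}
\item[i)] $|J(\bN,\rho)|\le2\log d_1$. The value $J(\bN,\rho)$ does not change if an isometry is applied to $F$, or if an independent system is added to $F$.
\item[ii)] $I_N(\bN\oplus\bL)=\max\{I_N(\bN),I_N(\bL)\}$. If $\rho$ is supported on the first summand, then $J(\bN\oplus\bL,\rho)=J(\bN,\rho)$.
\item[iii)] $J(\bN\ten\bL,\rho_1\ten\rho_2)=J(\bN,\rho_1)+J(\bL,\rho_2)$, and
\[I_N(\bN\ten\bL)\le I_{Nd_2}(\bN)+I_{Nd_1}(\bL).\]
In particular $I_1$ is superadditive and $I_{cb}$ is additive.
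\end{enumerate}
\end{prop}

\begin{proof}
For i), both $H_\N(\rho)$ and $H_{\N'}(\rho)$ are within $\log d_1$ of $H(\rho_F)$, and the two operations change them by equal amounts. For ii), let $\mu\rho_1$ and $(1-\mu)\rho_2$ be the diagonal blocks of $\rho$, with $\rho_1,\rho_2$ densities. Since $(\N\oplus\cL)'=\N'\oplus\cL'$, the binary entropy of $\mu$ cancels and
\[J(\N\oplus\cL,\rho)=\mu J(\N,\rho_1)+(1-\mu)J(\cL,\rho_2).\]
The first assertion of iii) is additivity of entropy on product states. The second is the telescoping argument of \cite{SSW,CLS}. Adding and subtracting $H_{\N'\ten\cL}(\rho)$ gives
\[J(\N\ten\cL,\rho)=J(\N,R_\cL(\rho))+J(\cL,R_{\N'}(\rho)),\]
where the outputs of $R_\cL$ and $R_{\N'}$ are counted as part of the reference system. For fixed $\cL$, the average of the first term over $\N$ is at most $I_{Nd_2}(\bN)$. For fixed $\N$, the average of the second term over $\cL$ is at most $I_{Nd_1}(\bL)$.
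\end{proof}

\subsection{Connection to quantum capacity}
A Stinespring isometry for $E_\N$ is given on the $i$th block by
\[\xi\ten\eta\longmapsto l_i^{-1/2}\sum_{s=1}^{l_i}(\xi\ten e_s)\ten(\ket i\ten\eta\ten e_s),\]
where the second bracket belongs to the environment. The entropies of the output and of the environment, each taken together with $F$, exceed $H_\N(\rho)$ and $H_{\N'}(\rho)$ by the same number $\sum_i\tr(p_i\rho)\log l_i$. In a dilation of $\Phi_\bN$ both sides also receive a copy of $j$. Therefore
\begin{equation}\label{chan}
J(\bN,\rho)=H(\Phi_\bN(\rho))-H(\Phi_\bN^c(\rho))
\end{equation}
for every density $\rho$ on $\cH\ten F$. As $\Phi_{\bN\ten\bL}=\Phi_\bN\ten\Phi_\bL$, we obtain from \eqref{LSD} and Proposition \ref{basic} that
\begin{equation}\label{sandwich}
I_c(\Phi_\bN)=I_1(\bN)\le Q(\Phi_\bN)=\sup_m\frac1mI_1(\bN^{\ten m})\le I_{cb}(\bN).
\end{equation}
If $\bN$ is rational, then $\Phi_\bN$ has a rational Choi matrix, because $E_\N$ is the orthogonal projection onto $\N$ for the Hilbert--Schmidt inner product.

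\begin{exam}\label{ex}
Two rational families will be needed later.
\begin{enumerate}
\item[a)] For rational $r>0$ let $s=\lceil r\rceil$. The family $\bL_r$ on $\C^{2^s}$ gives weight $r/s$ to $M_{2^s}$ and the remaining weight to the diagonal matrices. Then $J(\bL_r,\rho)=\frac rs(H(\rho)-H(\rho_F))$, so $I_1(\bL_r)=I_{cb}(\bL_r)=r$.
\item[b)] The family $\bS$ on $\C^2\ten\C^2$ gives weight $1/2$ to each of $M_2\ten1$ and $1\ten M_2$. These algebras are commutants of each other, so $J(\bS,\rho)=0$ for all $\rho$. The channel hands one of two qubits, chosen at random, to the receiver and the other to the environment.
\end{enumerate}
\end{exam}

\section{Maximal coherent information}

A \emph{game} $G$ consists of finite sets $X$ of questions and $A$ of answers, a rational probability distribution $\pi$ on $X\times X$, and a predicate $V(x,y,a,b)\in\{0,1\}$. A strategy consists of a unit vector $\psi\in F_1\ten F_2$ and POVMs $(M^x_a)_a$ on $F_1$ and $(N^y_b)_b$ on $F_2$. It wins with probability
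\[\sum_{x,y,a,b}\pi(x,y)V(x,y,a,b)\,\langle\psi,(M_a^x\ten N_b^y)\psi\rangle,\]
and $\val^*(G)$ is the supremum over all strategies. We write $(x,a)\perp(y,b)$ if either $\pi(x,y)>0$ and $V(x,y,a,b)=0$, or $x=y$ and $a\ne b$. A \emph{perfect strategy in} a finite von Neumann algebra $\R$ is a family of projections $P_a^x\in\R$ with
\begin{equation}\label{perfect}
\sum_aP_a^x=1\ \text{ for all }x,\qquad P_a^xP_b^y=0\ \text{ whenever }(x,a)\perp(y,b).
\end{equation}

\begin{theorem}[Ji, Natarajan, Vidick, Wright and Yuen {\cite[Section 12]{MIP}}]\label{mip}
There is an algorithm which assigns to each Turing machine $T$ a game $G_T$ with the following properties. If $T$ halts on the empty input, then $G_T$ has a perfect strategy in some matrix algebra. Otherwise $\val^*(G_T)\le1/2$.
\end{theorem}

In \cite{MIP} the halting case produces a finite dimensional strategy of value one which is projective and consistent. Its projections commute with the reduced density, and their restrictions to the support of that density satisfy \eqref{perfect}. Here one may take $X$ to be the disjoint union of the question sets of the two players.

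We now attach a weighted family to a game $G$. Put $n=|X|$ and $k=|A|$. Adding questions that are never asked affects neither the value nor the existence of perfect strategies. We may therefore assume that $n$ is a power of $2$, as large as we wish. Let
\[\Omega=\{0,1\}\times X\times A,\qquad\cH=\ell_2(\Omega).\]
A partition $\cP$ of $\Omega$ defines the block diagonal algebra $\N_\cP=\oplus_{B\in\cP}B(\ell_2(B))$, whose conditional expectation we denote by $E_\cP$. We use the following partitions.
\begin{enumerate}
\item[a)] $\cT$ sorts the triples $(t,x,a)$ by $t$, and $\cX$ sorts them by $(t,x)$.
\item[b)] For $(y,b)\in X\times A$, the partition $\cP_{yb}$ consists of the block
\[\{(1,y,b)\}\cup\{(0,x,a)\,:\,(x,a)\perp(y,b)\}\]
and singletons.
\item[c)] $\cQ_{yb}$ is the common refinement of $\cP_{yb}$ and $\cT$. It splits $(1,y,b)$ off that block.
\end{enumerate}
The rational family $\bN_G$ gives weight $\frac14$ to each of $B(\cH)$ and $\N_\cX'$, and weight $\frac1{4nk}$ to each of the $2nk$ algebras $\N_{\cP_{yb}}'$ and $\N_{\cQ_{yb}}$.

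For positive operators $\al,\beta$ put
\[h(\al,\beta)=H(\al)+H(\beta)-H(\al+\beta).\]
This function is homogeneous of degree one, it is nonnegative by Lemma \ref{discr}, and it vanishes if $\al\beta=0$. For a density $\rho$ on $\cH\ten F$, let $\rho_{txa}\in B(F)$ be its diagonal entries. We write $\rho_{tx}=\sum_a\rho_{txa}$ and $\si=\sum_{t,x}\rho_{tx}$.

\begin{lemma}\label{coh}
For every density $\rho$ on $\cH\ten F$,
\begin{equation}\label{key}
4J(\bN_G,\rho)\le\sum_{t,x}H(\rho_{tx})-H(\si)-\frac1{nk}\sum_{y,b}h\Big(\sum_{(x,a)\perp(y,b)}\rho_{0xa},\ \rho_{1yb}\Big).
\end{equation}
Equality holds if $\rho$ is diagonal with respect to $\Omega$, also when $B(F)$ is replaced by a finite von Neumann algebra.
\end{lemma}

\begin{proof}
For $B\subset\Omega$ let $\rho_B$ be the sum of the diagonal entries indexed by $B$. For any partition $\cP$ we have $H_{\N_\cP}(\rho)=H(E_\cP(\rho))$ and $H_{\N_\cP'}(\rho)=\sum_{B\in\cP}H(\rho_B)$. If $\cQ$ refines $\cP$, then \eqref{DN} gives
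\begin{equation}\label{pair}
J(\N_\cP,\rho)+J(\N_\cQ',\rho)=\sum_{B\in\cQ}H(\rho_B)-\sum_{B\in\cP}H(\rho_B)-D(E_\cP(\rho)||E_\cQ(\rho)).
\end{equation}
Apply \eqref{pair} to the pair $(\{\Omega\},\cX)$, and with the opposite sign to each pair $(\cP_{yb},\cQ_{yb})$. We find that the right side of \eqref{key} minus the left side equals
\[D(\rho||E_\cX(\rho))-\frac1{nk}\sum_{y,b}D(E_{\cP_{yb}}(\rho)||E_{\cQ_{yb}}(\rho)).\]
For diagonal $\rho$ all these terms vanish. In general $E_{\cQ_{yb}}=E_{\cP_{yb}}E_\cT$ and $\N_\cX\subset\N_\cT$. Data processing and \eqref{DN} then yield
\[D(E_{\cP_{yb}}(\rho)||E_{\cQ_{yb}}(\rho))\le D(\rho||E_\cT(\rho))\le D(\rho||E_\cX(\rho))\]
for each of the $nk$ pairs $(y,b)$.
\end{proof}

The first part of the right side of \eqref{key} rewards a reference system that knows nothing about the question. The second part penalizes one that cannot tell conflicting answers apart. Define the rational numbers
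\[v=\tfrac14\log(2n),\qquad\delta=\tfrac14\cdot10^{-4}(nk)^{-6}.\]

\begin{prop}\label{gap}\leavevmode
\begin{enumerate}
\item[i)] If $G$ has a perfect strategy in $\R$, then $J(\bN_G,\rho)=v$ for some density $\rho\in B(\cH)\ten\R$.
\item[ii)] If $G$ has a perfect strategy in $B(F)$, there is a density on $\cH\ten F\ten F$ whose two marginals on $\cH\ten F$ are equal to one density $\rho$ with $J(\bN_G,\rho)=v$.
\item[iii)] If $\val^*(G)\le1/2$, then $I_{cb}(\bN_G)\le v-\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
For i), take the diagonal density with $\rho_{txa}=P_a^x/(2n)$. Then $\rho_{tx}=1/(2n)$ and $\si=1$, and all the terms $h$ in \eqref{key} vanish by \eqref{perfect}. Hence $4J(\bN_G,\rho)=\log(2n)$. For ii), take
\[\frac1{2n\dim F}\sum_{t,x,a}\ketbra{t,x,a}\ten\frac{P_a^x\ten P_a^x}{\tr P_a^x},\]
omitting the zero projections. Both marginals are the state used in i).

For iii), put $\eps=4\delta$ and suppose that $4J(\bN_G,\rho)\ge\log(2n)-\eps$. After shrinking $F$ we may assume that $\si$ is invertible. Observe that
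\[\log(2n)-\sum_{t,x}H(\rho_{tx})+H(\si)=D\Big(\oplus_{t,x}\rho_{tx}\,\Big|\Big|\oplus_{t,x}\frac\si{2n}\Big).\]
By \eqref{key}, this relative entropy and the average of the terms $h$ add up to at most $\eps$, so each is at most $\eps$. Let $\al_{xa}=2n\rho_{0xa}$ and $\beta_{xa}=2n\rho_{1xa}$. By Pinsker's inequality and the homogeneity of $h$, the error terms of Lemma \ref{round} satisfy
\[\gamma\le2n\sqrt{2\eps}\le3n\sqrt\eps,\qquad\theta\le2n^2k\,\eps.\]
That lemma gives a strategy which loses with probability at most
\[8nk^2\theta+11n^2k^3\gamma\le(nk)^3(16\eps+33\sqrt\eps)\le49(nk)^3\sqrt\eps=0.49.\]
This contradicts $\val^*(G)\le1/2$.
\end{proof}

We can now prove Theorem \ref{A}.

\begin{theorem}\label{cb}
No algorithm computes $I_{cb}(\bN)$ within an additive error of $1$ for all rational $\bN$. Moreover, for some rational $\bN$ there are a finite von Neumann algebra $\R$ and a density $\rho\in B(\cH)\ten\R$ with $J(\bN,\rho)>I_{cb}(\bN)+1$.
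\end{theorem}

\begin{proof}
For a game $G$ let $m=\lceil3/\delta\rceil$ and $\bN=\bN_G^{\ten m}$. Take first $G=G_T$. By Propositions \ref{basic} and \ref{gap}, we have $I_{cb}(\bN)\ge mv$ if $T$ halts and $I_{cb}(\bN)\le mv-3$ otherwise. Both $\bN$ and $mv$ are computable from $T$, so an approximation within $1$ would decide the halting problem.

Next take $G$ from Lemma \ref{tracial}. It has $\val^*(G)\le1/2$, so $I_{cb}(\bN)\le mv-3$. It also has a perfect strategy in a finite von Neumann algebra, and the $m$th tensor power of the density in Proposition \ref{gap} i) has $J=mv$.
\end{proof}

\begin{rem}
It is asked in \cite{GJLL} whether matrix algebras and finite von Neumann algebras give the same complete modified logarithmic Sobolev constant. Theorem \ref{cb} does not settle that question. It does show that entropy inequalities between finite dimensional subalgebras do not in general pass from the first class of reference systems to the second.
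\end{rem}

\section{Applications to quantum capacity}

We first remove the reference system. Suppose that the sender feeds two copies of it into $\bS^{\ten m}$, one into the first qubits and one into the second qubits. The channel shuffles the two copies qubit by qubit, so the receiver is left with a fragment of each. We therefore encode both copies in a code that can be decoded from slightly more than half of the qubits. For most shuffles, the receiver then holds one complete copy and nothing of the other.

\begin{prop}\label{simulate}
Let $\bN$ be a weighted family on $\cH$. Let $\hat\rho$ be a density on $\cH\ten F\ten F$ whose two marginals on $\cH\ten F$ are both equal to $\rho$. Then
\[\sup_mI_1(\bN\ten\bS^{\ten m})\ge J(\bN,\rho).\]
\end{prop}

\begin{proof}
Given $\eps>0$, choose $m$ and an isometry $W:F\to(\C^2)^{\ten m}$ as in Lemma \ref{code}, and put
\[\tilde\rho=(1\ten W\ten W)\,\hat\rho\,(1\ten W\ten W)^*.\]
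The $i$th copy of $\bS$ acts on the $i$th qubits of the two codewords. For $S\subset\{1,\dots,m\}$ let $K_S$ consist of the qubits of the first codeword in $S$ and those of the second codeword in $S^c$. The family $\bS^{\ten m}$ gives weight $2^{-m}$ to each of the algebras $B(K_S)\ten1$, and the commutant of the algebra for $S$ is the algebra for $S^c$. Let $\tilde\rho_S$ be the marginal of $\tilde\rho$ on $\cH\ten K_S$. With trivial reference system we have
\begin{align*}
J(\bN\ten\bS^{\ten m},\tilde\rho)&=2^{-m}\sum_S\sum_jw_j\big(H_{\N_j}(\tilde\rho_S)-H_{\N_j'}(\tilde\rho_{S^c})\big)\\
&=2^{-m}\sum_SJ(\bN,\tilde\rho_S),
\end{align*}
where we exchanged $S$ and $S^c$ in the negative terms. In the last line $K_S$ plays the role of the reference system.

Suppose that $S^c$ is correctable. By \eqref{corr}, the part of the first codeword in $S$ is an isometric image of the first copy of $F$ together with an independent system. The part of the second codeword in $S^c$ is in a fixed state, independent of $\cH$ and of the first codeword. Hence $J(\bN,\tilde\rho_S)=J(\bN,\rho)$ by Proposition \ref{basic} i). If $S$ is correctable, the same holds with the two codewords interchanged. The remaining sets form a fraction at most $\eps$ of all sets, and for them we use $|J|\le2\log\dim\cH$. Thus
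\[I_1(\bN\ten\bS^{\ten m})\ge J(\bN,\rho)-4\eps\log\dim\cH.\qedhere\]
\end{proof}

The number $m$ depends on $\dim F$, which we cannot control. We therefore give the sender a second mode of operation, which earns exactly the threshold rate during the other $m-1$ channel uses.

\begin{theorem}\label{main}
Fix a rational $r>0$. From a Turing machine $T$ one can compute a rational weighted family $\bM_T$ whose channel $\Phi_T$ satisfies $Q(\Phi_T)>r$ if $T$ halts, and $Q(\Phi_T)=I_c(\Phi_T)=r$ otherwise.
\end{theorem}

\begin{proof}
Let $G=G_T$, with $n$ so large that $v\ge r+1$, and put
\[\la=\frac r{v-\delta/2}\in(0,1),\qquad\kappa=\frac{\la\delta}2.\]
Let $\bN_T$ be obtained from $\bN_G$ by multiplying all weights by $\la$ and giving weight $1-\la$ to the diagonal matrices. Then $J(\bN_T,\rho)=\la J(\bN_G,\rho)$. Note that $\la v=r+\kappa$ and $\la(v-\delta)=r-\kappa$. With the families of Example \ref{ex}, define
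\[\bK_T=\bN_T\oplus\bL_r,\qquad\bM_T=\bK_T\ten\bS.\]
By Proposition \ref{basic} we always have $I_1(\bM_T)\ge I_1(\bK_T)\ge r$.

Suppose that $T$ does not halt. Then $I_{cb}(\bN_T)\le r-\kappa$ by Proposition \ref{gap} iii). From \eqref{sandwich} and Proposition \ref{basic},
\[r\le I_c(\Phi_T)\le Q(\Phi_T)\le I_{cb}(\bK_T)+I_{cb}(\bS)=\max\{I_{cb}(\bN_T),r\}=r.\]

Suppose that $T$ halts. Regard the density of Proposition \ref{gap} ii) as supported on the first summand of $\bK_T$. Its marginal $\rho$ satisfies $J(\bK_T,\rho)=r+\kappa$. By Proposition \ref{simulate} there is an $m\ge1$ with $I_1(\bK_T\ten\bS^{\ten m})>r$. Reordering tensor factors and using superadditivity, we obtain
\[I_1(\bM_T^{\ten m})\ge I_1(\bK_T\ten\bS^{\ten m})+(m-1)I_1(\bK_T)>mr.\]
Hence $Q(\Phi_T)>r$.
\end{proof}

In the next statement, channels are given by rational Choi matrices.

\begin{cor}\label{uses}\leavevmode
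\begin{enumerate}
\item[i)] Fix a rational $r>0$. There is no computable function $f$ such that $Q(\Phi)>r$ implies $I_c(\Phi^{\ten m})>mr$ for some $m\le f(\Phi)$.
\item[ii)] It is undecidable whether $Q(\Phi)=I_c(\Phi)$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $d\ge4$ be the input dimension of $\Phi_T$. Repeated use of Proposition \ref{basic} gives
\begin{equation}\label{finite}
\frac1mI_c(\Phi_T^{\ten m})\le I_{d^{m-1}}(\bM_T)\le I_{d^m}(\bK_T)=\max\{I_{d^m}(\bN_T),r\}.
\end{equation}
For given $m$, the number $I_{d^m}(\bN_T)$ can be computed to any precision by a search over a finite net of densities, since entropy has an explicit modulus of continuity in fixed dimension. Compute it with error less than $\kappa/2$, and say that $T$ \emph{passes test $m$} if the result exceeds $r-\kappa/2$. If $T$ passes, then $I_{cb}(\bN_T)>r-\kappa$, so $T$ halts. If $T$ fails, then $I_{d^m}(\bN_T)<r$, and \eqref{finite} shows that $I_c(\Phi_T^{\ten m'})=m'r$ for all $m'\le m$.

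If $f$ as in i) existed, then $T$ would halt exactly when it passes test $f(\Phi_T)$. For ii), run test $1$. If $T$ passes, it halts. If it fails, then $I_c(\Phi_T)=r$, so $T$ halts exactly when $Q(\Phi_T)\ne I_c(\Phi_T)$. In both cases we could decide the halting problem.
\end{proof}

We turn to the assisted capacity. Let $\Sigma_N$ be the channel whose input space is the symmetric subspace of $\C^N\ten\C^N$ and which gives the first factor to the receiver and the second to the environment. The capacity with symmetric side channels \cite{SSW} is
\[Q_{ss}(\Phi)=\sup_NQ(\Phi\ten\Sigma_N).\]

\begin{theorem}\label{ss}
No algorithm computes $Q_{ss}(\Phi_\bN)$ within an additive error of $1$ for all rational $\bN$.
\end{theorem}

\begin{proof}
Consider any input of $\Phi_\bN^{\ten m}\ten\Sigma_N^{\ten m}$. It is invariant under exchanging the factors sent to the receiver with those sent to the environment. Its marginals on $\cH^{\ten m}$ together with either group of factors are therefore the same density $\omega$, and by \eqref{chan} its coherent information is $J(\bN^{\ten m},\omega)$. It follows that $Q_{ss}(\Phi_\bN)\le I_{cb}(\bN)$.

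Conversely, let $\hat\rho$ and $\rho$ be as in Proposition \ref{simulate}. The isometry
\[\xi\ten\eta\longmapsto2^{-1/2}\big((\ket0\ten\xi)\ten(\ket1\ten\eta)+(\ket1\ten\eta)\ten(\ket0\ten\xi)\big)\]
maps $F\ten F$ into the input space of $\Sigma_{2\dim F}$. If we apply it to $\hat\rho$, the marginal $\omega$ is $\rho$ together with an independent bit. Hence $Q_{ss}(\Phi_\bN)\ge J(\bN,\rho)$.

Now let $\bN=\bN_{G_T}^{\ten m}$ with $m=\lceil3/\delta\rceil$. If $T$ halts, the $m$th tensor power of the density in Proposition \ref{gap} ii) shows that $Q_{ss}(\Phi_\bN)\ge mv$. Otherwise $Q_{ss}(\Phi_\bN)\le mv-3$.
\end{proof}

\begin{rem}\label{limits}
When $T$ halts, the excess over $r$ exhibited in Theorem \ref{main} is of order $\kappa/m$, and $m$ grows with the dimension of the strategy. Our argument therefore does not exclude an algorithm that approximates $Q$ to a prescribed precision. It also needs $r>0$. Approximability of $Q$ and decidability of $Q(\Phi)>0$ are left open here.
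\end{rem}

\appendix
\section{}

\subsection{From entropy to strategies}
The first lemma is the familiar bound on the guessing probability by conditional entropy (cf.\ \cite{KRS}).

\begin{lemma}\label{discr}
For positive $\al,\beta\in B(F)$ there is a projection $\Pi$ with
\[\tr(\al\Pi)+\tr(\beta(1-\Pi))\le h(\al,\beta).\]
\end{lemma}

\begin{proof}
By homogeneity we may assume $\tr(\al+\beta)=1$. Let $\Pi$ be the support of $(\beta-\al)_+$ and let $e$ be the left side. The operator $Y=\al+(\beta-\al)_+$ dominates $\al$ and $\beta$, and $\tr Y=1-e$. By operator monotonicity of the logarithm, $H(\al)+H(\beta)\ge-\tr((\al+\beta)\log Y)$. Therefore
\[h(\al,\beta)\ge D\Big(\al+\beta\,\Big|\Big|\frac Y{1-e}\Big)-\log(1-e)\ge e.\qedhere\]
\end{proof}

\begin{lemma}\label{round}
Let $G$ be a game with $n$ questions and $k$ answers, let $\si$ be an invertible density on $F$, and let $\al_{xa},\beta_{xa}\in B(F)$ be positive. Put $\al_x=\sum_a\al_{xa}$, $\beta_x=\sum_a\beta_{xa}$, $L_{yb}=\sum_{(x,a)\perp(y,b)}\al_{xa}$ and
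\[\gamma=\sum_x\big(\|\al_x-\si\|_1+\|\beta_x-\si\|_1\big),\qquad\theta=\sum_{y,b}h(L_{yb},\beta_{yb}).\]
Then some strategy for $G$ loses with probability at most $8nk^2\theta+11n^2k^3\gamma$.
\end{lemma}

\begin{proof}
We begin with the first player. The operator $\omega=\si+\sum_x|\al_x-\si|$ satisfies
\begin{equation}\label{om}
\omega\ge\al_x,\qquad\tr(\omega-\al_x)\le2\gamma,\qquad\tr\omega\ge1,\qquad L_{yb}\le n\omega.
\end{equation}
Choose $\tilde\al_{xa}\ge\al_{xa}$ with $\sum_a\tilde\al_{xa}=\omega$. With respect to an orthonormal basis $(f_i)$ of $F$, let
\[\psi=(\tr\omega)^{-1/2}\sum_if_i\ten\omega^{1/2}f_i,\qquad M_a^x=(\omega^{-1/2}\tilde\al_{xa}\omega^{-1/2})^{\mathsf T}.\]
Then $(M^x_a)_a$ is a POVM and $\langle\psi,(M_a^x\ten N)\psi\rangle=\tr(\tilde\al_{xa}N)/\tr\omega$ for all $N\in B(F)$. For any POVMs $(N_b^y)_b$ of the second player, the probability of losing is thus at most
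\begin{equation}\label{lose}
\sum_{(x,a)\perp(y,b)}\tr(\tilde\al_{xa}N_b^y)\le\sum_{y,b}\tr(L_{yb}N_b^y)+2n^2\gamma.
\end{equation}

Fix $y$. Let $\Pi_b$ be the projection given by Lemma \ref{discr} for the pair $(L_{yb},\beta_{yb})$, and set
\[Z=\sum_b\Pi_b,\qquad e_y=\sum_b\big(\tr(L_{yb}\Pi_b)+\tr(\beta_{yb}(1-\Pi_b))\big).\]
Then $\sum_ye_y\le\theta$ and $\|1-Z\|\le k$. We claim that
\begin{equation}\label{nearly}
\tr(\omega(1-Z)^2)\le2ke_y+3k^2\gamma.
\end{equation}
Since $(y,a)\perp(y,b)$ for $a\ne b$, we have
\[u:=\sum_{a\ne b}\tr(\al_{ya}\Pi_b)\le\sum_b\tr(L_{yb}\Pi_b)\le e_y.\]
Moreover $\|\al_y-\beta_y\|_1\le\gamma$ and $1-Z\le1-\Pi_b$, so
\begin{align*}
u':=\sum_a\tr(\al_{ya}(1-\Pi_a))&=\tr(\al_y(1-Z))+u\\
&\le\sum_b\tr(\beta_{yb}(1-\Pi_b))+k\gamma+u\le e_y+k\gamma.
\end{align*}
For each $a$ write $1-Z=(1-\Pi_a)-\sum_{b\ne a}\Pi_b$, a sum of $k$ terms. By the Cauchy--Schwarz inequality,
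\[\tr(\al_y(1-Z)^2)=\sum_a\|(1-Z)\al_{ya}^{1/2}\|_2^2\le k(u+u')\le2ke_y+k^2\gamma.\]
Together with \eqref{om} this proves \eqref{nearly}.

Let $z$ be the support projection of $Z$ and let $Z^{-1/2}$ be taken on that support. Define $N_b^y=Z^{-1/2}\Pi_bZ^{-1/2}$, and add $1-z$ to one of these operators to obtain a POVM. We have
\[\Pi_bZ^{-1/2}=\Pi_b+\Pi_bZ^{-1/2}(1-Z^{1/2}),\qquad\|\Pi_bZ^{-1/2}\|\le1,\]
and both $(1-Z^{1/2})^2$ and $1-z$ are at most $(1-Z)^2$. For $L\ge0$ it follows that
\[\tr(LN_b^y)\le\|\Pi_bZ^{-1/2}L^{1/2}\|_2^2+\tr(L(1-z))\le2\tr(L\Pi_b)+3\tr(L(1-Z)^2).\]
Take $L=L_{yb}\le n\omega$, sum over $b$ and use \eqref{nearly}:
\[\sum_b\tr(L_{yb}N_b^y)\le2e_y+3nk\,(2ke_y+3k^2\gamma).\]
Summing over $y$, we see that \eqref{lose} is at most $(2+6nk^2)\theta+(9n^2k^3+2n^2)\gamma$.
\end{proof}

\subsection{Codes with a sharp threshold}
Let $W:F\to(\C^2)^{\ten m}$ be an isometry. A set $S\subset\{1,\dots,m\}$ is \emph{correctable} if $W^*OW\in\C1$ for every operator $O$ acting on the qubits in $S$ \cite{KL}. In that case $W^*OW=\varphi(O)1$ for a state $\varphi$. Let $\eta\in K\ten(\C^2)^{\ten S}$ be a minimal purification of $\varphi$. By uniqueness of the minimal Stinespring dilation, there is an isometry $U:F\ten K\to(\C^2)^{\ten S^c}$ with
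\begin{equation}\label{corr}
W\xi=(U\ten1_S)(\xi\ten\eta)\qquad\text{for all }\xi\in F.
\end{equation}

\begin{lemma}\label{code}
For every $F$ and $\eps>0$ there are $m\ge1$ and an isometry $W:F\to(\C^2)^{\ten m}$ such that $S$ or $S^c$ is correctable for at least $(1-\eps)2^m$ sets $S$.
\end{lemma}

\begin{proof}
We may assume $\dim F=2^\ell$. We use a random code of Calderbank--Shor--Steane type \cite{CS,Steane}. Let $m=2s$ with $s\ge\ell$, and choose uniformly a pair of subspaces $C_2\subset C_1\subset\mathbb F_2^m$ of dimensions $s$ and $s+\ell$. Let $W$ map $F$ onto the span of the vectors $\sum_{c\in C_2}\ket{u+c}$, $u\in C_1$.

The operators $O_{f,g}\ket u=(-1)^{g\cdot u}\ket{u+f}$, with $f,g\in\mathbb F_2^m$ supported in $S$, span the operators acting on $S$. We have $W^*O_{f,g}W=0$ unless $f\in C_1$ and $g\in C_2^\perp$. So $S$ is correctable if neither $C_1$ nor $C_2^\perp$ contains a nonzero vector supported in $S$. A fixed nonzero vector lies in $C_1$ with probability at most $2^{\ell-s}$, and in $C_2^\perp$ with probability at most $2^{-s}$. Hence a set with $|S|\le s-t$ fails to be correctable with probability at most $2^{\ell+1-t}$.

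The fraction of sets for which both $|S|$ and $|S^c|$ exceed $s-t$ is at most $2t\binom{2s}s4^{-s}\le2t/\sqrt s$. The expected fraction of sets for which neither $S$ nor $S^c$ is correctable is therefore at most $2^{\ell+1-t}+2t/\sqrt s$. Choose first the integer $t$ and then $s$ so that this is below $\eps$, and fix a pair $C_2\subset C_1$ that does at least as well as the average.
\end{proof}

\subsection{Strategies in finite von Neumann algebras}
The following consequence of Theorem \ref{mip} is known. It is the argument by which Connes' embedding problem is refuted in \cite{MIP}, combined with a tracial form of the hierarchy of \cite{NPA} (see also \cite{PSSTW}). We include it for completeness.

\begin{lemma}\label{tracial}
There is a game $G$ with $\val^*(G)\le1/2$ that has a perfect strategy in a finite von Neumann algebra.
\end{lemma}

\begin{proof}
Consider noncommutative polynomials in self-adjoint variables $p_a^x$. The \emph{relations} of $G$ are $(p_a^x)^2-p_a^x$, $\sum_ap_a^x-1$, and $p_a^xp_b^y$ for $(x,a)\perp(y,b)$. Call $G$ \emph{$s$-feasible} if there is a linear functional $\varphi$ on polynomials of degree at most $2s$ such that
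\[\varphi(1)=1,\quad\varphi(f^*f)\ge0,\quad|\varphi(w)|\le1,\quad\varphi(uw)=\varphi(wu),\quad\varphi(ugw)=0\]
for all polynomials $f$, monomials $u,w$ and relations $g$ for which these expressions are defined. For each $s$ this is a first order statement about real numbers, so it is decidable by Tarski's theorem.

A perfect strategy in $(\R,\tau)$ makes $G$ feasible for all $s$. Conversely, if $G$ is feasible for all $s$, a diagonal subsequence of the functionals converges to a tracial state that vanishes on the ideal generated by the relations. In its GNS representation the variables act as projections satisfying \eqref{perfect}, and they generate a finite von Neumann algebra. Thus the games with no perfect strategy in any finite von Neumann algebra form a recursively enumerable set.

This set contains no $G_T$ with $T$ halting. If it contained $G_T$ for every non-halting $T$, then the non-halting machines would be recursively enumerable, which is false. Hence $G_T$ has the required properties for some non-halting $T$.
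\end{proof}

\end{document}
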